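\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bz}{\bm\zeta}
\DeclareMathOperator{\rk}{rk}

\title{Tight incidence bounds for curves\\ with almost two degrees of freedom}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Sharir, Solomon and Zlydenko showed that $m$ points and $n$ curves in $\RR^3$, taken from a three-parameter family with almost two degrees of freedom, have $O(m^{3/5}n^{3/5}+m+n)$ incidences, up to terms that account for degenerate surfaces in the primal and dual spaces. They asked whether this is tight. We show that the worst-case number of incidences is
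\[
\Theta\bigl(m^{1/2}n^{2/3}+m^{2/3}n^{1/2}+m^{2/3}n^{1/3}q^{1/3}+m+n\bigr),
\]
where $q$ bounds the number of curves on a degenerate primal surface. The upper bound holds for every family with almost two degrees of freedom. It needs no parameterization and no assumption on the dual space, and it has no $\varepsilon$ in the exponents. For three-parameter families it also holds over $\CC$.

We also obtain tight bounds for anchored unit circles and for tangencies between directed points and circles, and we improve the bound of Sharir, Sheffer and Zahl for arbitrary unit circles in $\RR^3$. The main tool is a polynomial method carried out over the Witt vectors.
\end{abstract}

\section{Introduction}

\paragraph{Our results: An overview.}
We determine, up to a constant factor, the maximum number of incidences between points and curves with almost two degrees of freedom in three dimensions. For $m=n$, and in the absence of degenerate surfaces, the exponent $6/5$ of Sharir, Solomon and Zlydenko~\cite{SSZl} drops to its optimal value $7/6$. We first recall the background and then state the results.

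\paragraph{Incidence problems.}
For a set $P$ of $m$ points and a set $C$ of $n$ curves, $I(P,C)$ is the number of pairs $(x,\gamma)\in P\times C$ with $x\in\gamma$. All our curves are irreducible, algebraic and of constant degree. For lines in the plane, Szemer\'edi and Trotter~\cite{ST} proved the tight bound $O(m^{2/3}n^{2/3}+m+n)$. We will use the following extension, which carries over to $\RR^3$ by a generic projection.

\begin{theorem}[Pach and Sharir~\cite{PS}]\label{thm:PS}
If any two points of $P\subset\RR^2$ lie on $O(1)$ curves of $C$, then $I(P,C)=O(m^{2/3}n^{2/3}+m+n)$.
\end{theorem}

In three dimensions one can do better if the curves do not concentrate on surfaces. For lines with at most $q$ in a plane, Guth and Katz~\cite{GK} obtained the bound $O(m^{1/2}n^{3/4}+m^{2/3}n^{1/3}q^{1/3}+m+n)$. Sharir and Solomon~\cite{SS} extended it to curves, with planes replaced by infinitely ruled surfaces. As in~\cite{SS}, an irreducible complex surface $V$ is \emph{infinitely ruled} by a family $\cC$ if a generic point of $V$ lies on infinitely many curves of $\cC$ contained in $V$. Real curves and families are complexified for this purpose.

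\paragraph{Almost two degrees of freedom.}
A family $\cC$ of curves in $\RR^3$ has \emph{almost two degrees of freedom}~\cite{SSZl} if two curves share $O(1)$ points, two points lie on $O(1)$ curves, and there is a nonzero polynomial $F$ in six variables such that distinct points $x,y$ lie on a common curve exactly when $F(x,y)=0$.

\begin{theorem}[Sharir, Solomon and Zlydenko~\cite{SSZl}]\label{thm:old}
Let $\cC$ be a $3$-parameterizable family with almost two degrees of freedom in which not all pairs of curves meet. Let $C\subset\cC$, and assume that the duals of the points of $P$ are curves. If an infinitely ruled surface contains at most $\pi$ curves of $C$, and an infinitely ruled dual surface contains at most $\delta$ of the dual curves, then
\[
I(P,C)=O\bigl(m^{3/5}n^{3/5}+(m^{11/15}n^{2/5}+n^{8/9})\delta^{1/3}+m^{2/3}n^{1/3}\pi^{1/3}+m+n\bigr).
\]
\end{theorem}

They also proved the bound $O(m^{3/5}n^{3/5}+m+n)$ in two instances. The first concerns \emph{anchored} unit circles in $\RR^3$, meaning those through the origin. The second, which builds on Ellenberg, Solymosi and Zahl~\cite{ESZ}, concerns tangencies in the plane between circles and \emph{directed points}, that is, points equipped with a direction. They asked whether this bound is ever tight. For related work, see Rudnev~\cite{Rud} on lines in a linear complex, and Maldague and Ortiz~\cite{MO} on tangencies among well-spaced circles.

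\paragraph{Our results.}
Call an irreducible surface $V\subset\CC^3$ \emph{null} if $F$ vanishes on $V\times V$.

\begin{theorem}\label{thm:main}
Let $\cC$ be any family of curves in $\RR^3$ with almost two degrees of freedom. Let $P$ be a set of $m$ points and $C$ a set of $n$ curves of $\cC$, at most $q$ of which lie on any null surface, where $q\ge1$. Then
\[
I(P,C)=O\bigl(m^{1/2}n^{2/3}+m^{2/3}n^{1/2}+m^{2/3}n^{1/3}q^{1/3}+m+n\bigr),
\]
with a constant that depends only on $\cC$.
\end{theorem}

We deduce this from a statement over $\CC$ that does not involve $F$. A family is \emph{constructible} if it is a constructible subset of the Chow variety of curves of bounded degree; see~\cite{GZ}.

\begin{theorem}\label{thm:three}
Let $\cC$ be a constructible family of curves in $\CC^3$, of dimension at most three, such that no surface contains a three-dimensional subfamily. Let $P$ be a set of $m$ points and $C$ a set of $n$ curves of $\cC$, at most $\pi$ of which lie on any surface infinitely ruled by $\cC$. Then
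\[
I(P,C)=O\bigl(m^{1/2}n^{2/3}+m^{2/3}n^{1/2}+m^{2/3}n^{1/3}\pi^{1/3}+m+n\bigr).
\]
\end{theorem}

Theorem~\ref{thm:three} covers the families of Theorem~\ref{thm:old}. Indeed, a three-dimensional subfamily on a surface would give a five-dimensional set of triples $(\gamma,x,y)$, with $x,y\in\gamma$, over a four-dimensional set of pairs. Some two points would then lie on infinitely many curves.

Compared with Theorem~\ref{thm:old}, the terms with $\delta$ disappear. Moreover,
\[
m^{1/2}n^{2/3}=(m^{3/5}n^{3/5})^{5/6}n^{1/6},\qquad m^{2/3}n^{1/2}=(m^{3/5}n^{3/5})^{5/6}m^{1/6}.
\]
So the leading term improves throughout the range $n^{2/3}\ll m\ll n^{3/2}$ in which it was superlinear. In each of the two instances, only one of the new terms is needed.

\begin{theorem}\label{thm:two}
\textup{(a)} Any $m$ points and $n$ anchored unit circles in $\RR^3$ have $O(m^{2/3}n^{1/2}+m+n)$ incidences.

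\textup{(b)} Any $m$ directed points and $n$ circles in the plane have $O(m^{1/2}n^{2/3}+m+n)$ tangencies.
\end{theorem}

\begin{theorem}\label{thm:tight}
There is one family of lines in $\RR^3$ for which Theorems~\ref{thm:main} and~\ref{thm:three} are tight for all $m$, $n$ and $1\le q=\pi\le n$. Both parts of Theorem~\ref{thm:two} are tight for all $m$ and $n$.
\end{theorem}

Another problem posed in~\cite{SSZl} is to improve the bound $O(m^{5/11}n^{9/11}+m^{2/3}n^{1/2}q^{1/6}+m+n)$, which Sharir, Sheffer and Zahl~\cite{SSZ} proved, up to subpolynomial factors, for unit circles that are not anchored. The next bound has a smaller leading term whenever $m\ll n^{3/2}$. We do not claim that it is tight.

\begin{theorem}\label{thm:unit}
Any $m$ points and $n$ unit circles in $\RR^3$, with at most $q$ circles on a plane or sphere, have $O(m^{7/15}n^{4/5}+m^{2/3}n^{1/3}q^{1/3}+m+n)$ incidences.
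\end{theorem}

\paragraph{The technique.}
The incident pairs $(x,\gamma)$ form a variety of dimension four. One can move in it by sliding $x$ along $\gamma$ or by turning $\gamma$ about $x$. In the nondegenerate case these two motions and their commutators give directions of weights $1,1,2,3$, whose sum is $7$. Modulo a power of a large prime there are seven independent functions, and not just four, that behave like polynomials of low degree along both motions. We apply the polynomial method to these functions.

Several ingredients are borrowed. The weights and the nilpotent approximation come from sub-Riemannian geometry~\cite{Bel,RS}; Tao and Wright~\cite{TW} used them for the analogous continuous problem on averages along curves. Functions of Witt components are the $p$-jets of Buium~\cite{Bui}, and our use of them was suggested by the role of lifts modulo $p^2$ in Langer's proof of the Bogomolov inequality~\cite{Lan}. Lemma~\ref{lem:zero} is in the spirit of Dyson's lemma~\cite{Dys}, and of the multiplicity estimate in Lewko's proof of the Szemer\'edi--Trotter theorem over arbitrary fields~\cite{Lew}. The extrapolation step is the method of multiplicities~\cite{DKSS}.

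Section~\ref{sec:hor} develops the method. Sections~\ref{sec:unit} and~\ref{sec:tan} apply it to circles, and Section~\ref{sec:gen} treats general families and the lower bounds.

\section{Rich horizontal curves}\label{sec:hor}

\paragraph{The setup.}
Varieties in this section are locally closed subsets of complex affine spaces. A variety, a map or a subbundle of a tangent bundle has \emph{constant complexity} if it, or its graph, is defined by $O(1)$ equations and inequations of degree $O(1)$ in $O(1)$ variables. The constants below depend only on these bounds.

Let $Z$ be smooth and irreducible, and let $H$ be an algebraic subbundle of $TZ$. Put $H^0=0$, $H^1=H$ and $H^{l+1}=H^l+[H,H^l]$ for $l\ge1$. We call $(Z,H)$ \emph{regular} if each $H^l$ has constant rank and $H^N=TZ$ for some $N$. Its \emph{homogeneous dimension} is
\[
Q=\sum_{l\ge0}(\dim Z-\rk H^l).
\]
Thus $Q=\dim Z$ if $H=TZ$. We have $Q=4$ if the ranks are $(2,3)$, and $Q=7$ if they are $(2,3,4)$. A curve is \emph{horizontal} if it is everywhere tangent to $H$.

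\begin{theorem}\label{thm:hor}
Let $(Z,H)$ and $(A,H_A)$ be regular, with homogeneous dimensions $Q$ and $Q_A$, and let $\varphi\colon Z\to A$ be a submersion with $d\varphi(H)\subset H_A$. Let $\Gamma$ be a finite set of smooth irreducible horizontal curves in $Z$. Assume that the two pairs, the map and each curve have constant complexity. Let $U\subset Z$ be finite and nonempty, and let $r\ge k\ge k_0$, where $k_0$ is a suitable constant. Suppose that
\begin{enumerate}
\item[(i)] at each $z\in U$, the tangents of the curves of $\Gamma$ through $z$ span $H_z$; and
\item[(ii)] each curve of $\Gamma$ contains at least $r$ points of $U$, or lies in a fiber of $\varphi$ and contains at least $k$ points of $U$.
\end{enumerate}
Then $|U|=\Omega(r^{Q_A}k^{Q-Q_A})$.
\end{theorem}

We apply the theorem in the following form.

\begin{corollary}\label{cor:count}
Let $(Z,H)$, $(A_1,H_1)$ and $(A_2,H_2)$ be regular, with homogeneous dimensions $Q$, $Q_1$ and $Q_2$. Let $\varphi_j\colon Z\to A_j$ be submersions with one-dimensional fibers, such that $H=\ker d\varphi_1\oplus\ker d\varphi_2$ and $d\varphi_j(H)\subset H_j$. Assume that all these have constant complexity. If $U\subset Z$ is finite, $|\varphi_1(U)|\le m$ and $|\varphi_2(U)|\le n$, then either $|U|=O(m+n)$ or
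\[
|U|^{Q-1}=\begin{cases}O(m^{Q-Q_1}n^{Q_1})&\text{if }m\ge n,\\ O(m^{Q_2}n^{Q-Q_2})&\text{if }m\le n.\end{cases}
\]
\end{corollary}

\begin{proof}
By symmetry we may assume $m\ge n$. Let $c=O(1)$ bound the number of components of a fiber, and put $k=|U|/(4cm)$ and $r=|U|/(4cn)$. If $k<k_0$ then $|U|=O(m)$.

Otherwise, repeatedly delete the points on any component of a $\varphi_1$-fiber that has fewer than $k$ remaining points, or of a $\varphi_2$-fiber that has fewer than $r$. At most $|U|/2$ points are deleted. Theorem~\ref{thm:hor} applies, with $\varphi=\varphi_1$, to the surviving points and the components that meet them. It gives $|U|=\Omega(r^{Q_1}k^{Q-Q_1})$, which is the claim.
\end{proof}

\subsection{Coordinates and Witt vectors}\label{sec:prelim}

Fix the data of Theorem~\ref{thm:hor}. Put $d=\dim Z$, and let $N\le d$ be least with $H^N=TZ$.

\paragraph{Charts.}
A \emph{chart} is a variety of the form
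\[
\{(x,y,y')\in\CC^e\times\CC\times\CC \mid g(x,y)=0,\ y'h(x,y)=1\},
\]
where $g$ is irreducible and monic in $y$, and $h$ is a multiple of $\partial g/\partial y$. On a chart, the Jacobian matrix of the two equations with respect to $(y,y')$ has a polynomial inverse.

Given a finite subset of a smooth irreducible variety, a generic linear projection identifies a Zariski neighborhood of the subset with a chart. The complexity of this chart does not depend on the subset. Likewise, generic combinations of generators of a vector bundle form a frame near the subset. So we may shrink $A$, $Z$ and the curves, without losing any point of $U$, and assume the following.
\begin{itemize}
\item They are all charts, and $\varphi$ and the inclusions of the curves are polynomial maps of degree $O(1)$.
\item The $x$-coordinate of each curve, which we denote by $a$, separates the points of $U$ on it.
\item There are vector fields $X_1,\dots,X_d$ on $Z$ and weights $1\le w_i\le N$ such that the $X_i$ with $w_i\le l$ form a frame of $H^l$. The matrix $(X_ix_j)$ and its inverse are polynomial of degree $O(1)$. The same holds on $A$.
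\end{itemize}

\paragraph{Exponential coordinates.}
For $z\in Z$, let $\psi_z(\zeta)$ be the formal point of $Z$, with $\psi_z(0)=z$, whose $x$-coordinates are the Taylor polynomials of degree $N$ of those of $\exp(\sum_i\zeta_iX_i)z$. Solving for $y$ and $y'$ order by order gives
\begin{equation}\label{eq:psi}
\psi_z(\zeta)=z+\sum_{\alpha\ne0}c_\alpha(z)\zeta^\alpha,\qquad \deg c_\alpha=O(|\alpha|).
\end{equation}
(A bound of the form $c(2|\alpha|-1)$ is preserved by the recursion.) The coefficients lie in the ring generated by $1/N!$ and the coefficients of the data.

Give $\zeta_i$ and $\eta_i$ the weight $w_i$. The frame identifies $\CC^d$ with the graded nilpotent Lie algebra $\bigoplus_l H^l_z/H^{l-1}_z$, which is generated by $H_z$. Let $*$ be its Baker--Campbell--Hausdorff group law. Then $(\zeta*\eta)_i$ is a homogeneous polynomial of weight $w_i$. The next lemma is the standard nilpotent approximation~\cite{Bel,RS}.

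\begin{lemma}\label{lem:nil}
\textup{(a)} Define $\Theta=\Theta_z$ by $\psi_{\psi_z(\zeta)}(\eta)=\psi_z(\Theta(\zeta,\eta))$. Then $\Theta_i$ equals $(\zeta*\eta)_i$ plus terms of weight greater than $w_i$.

\textup{(b)} Let $\gamma$ be a parameterized horizontal curve with $\gamma(a)=z$ and $\gamma'(a)=\xi\in H_z$. Define $\kappa$ by $\gamma(a+b)=\psi_z(\kappa(b))$. Then $\kappa_i(b)=b\xi_i+O(b^{w_i+1})$.
\end{lemma}

\begin{proof}
The truncation affects only terms of degree greater than $N$, so we may use the exact exponential. Write $[X_i,X_j]=\sum_l c_{ij}^lX_l$, where $c_{ij}^l=0$ if $w_l>w_i+w_j$. The pullback $\omega_t$ of the dual coframe under $\zeta\mapsto\exp(t\sum\zeta_iX_i)z$ satisfies
\[
\partial_t\omega_t^l=d\zeta_l-\sum_{i,j}c_{ij}^l\zeta_i\omega_t^j,\qquad\omega_0=0.
\]
Hence $\omega_t^l$ has no terms of weight below $w_l$, and the terms of weight $w_l$ solve the same equations for the nilpotent Lie algebra. So after the substitution $\zeta_i\mapsto\tau^{w_i}\zeta_i$, the fields $\tau^{w_i}X_i$ are regular at $\tau=0$, where they become the left-invariant fields of $*$. Both claims follow by rescaling the differential equations that define $\Theta$ and $\kappa$ and putting $\tau=0$.
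\end{proof}

For each $z\in U$, choose $\xi^1,\dots,\xi^d$, with repetitions allowed, among the tangent vectors $d\gamma/da$ at $z$ of the curves of $\Gamma$, so that the map
\begin{equation}\label{eq:word}
(b_1,\dots,b_d)\longmapsto b_1\xi^1*\cdots*b_d\xi^d
\end{equation}
is dominant. This is possible because these vectors generate the group, by (i): as long as the image of a product is not dense, some further factor raises its dimension. The Jacobian of \eqref{eq:word} is then a nonzero polynomial.

\paragraph{Choosing a prime.}
Cassels~\cite{Cas} proved that a finitely generated field of characteristic zero embeds in $\mathbb Q_p$, for infinitely many primes $p$, in such a way that a prescribed finite set of nonzero elements become units. We may therefore assume that all our data are defined over $\ZZ_p$, with $p$ as large as we wish, and that modulo $p$:
\begin{itemize}
\item the points of $U$ on each curve have distinct coordinates $a$;
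\item $\varphi$ is a submersion at the points of $U$, and the Jacobians of the maps \eqref{eq:word} are nonzero;
\item the polynomials $g$ of the charts are absolutely irreducible (by the Bertini--Noether theorem).
\end{itemize}
No constant below depends on $p$. We write $K=\overline{\mathbb F}_p$ and use a bar for reduction.

\paragraph{Witt vectors.}
For a $K$-algebra $R$, let $W(R)$ be the ring of Witt vectors $\ba=(a_0,\dots,a_{N-1})$ of length $N$. It is a $\ZZ_p$-algebra. We use the following standard facts~\cite[Chapter II]{Ser}, in which the $l$th component has weight $p^l$.
\begin{enumerate}
\item[(W1)] The component $(\ba+\bb)_l$ is homogeneous of weight $p^l$, and equals $a_l+b_l$ plus a polynomial in earlier components. The component $(\ba\bb)_l$ is a polynomial that is homogeneous of weight $p^l$ in each of $\ba$ and $\bb$.
\item[(W2)] The vectors whose first $l$ components vanish form an ideal $J_l$. We have $W(R)/J_1=R$, $J_lJ_{l'}\subset J_{l+l'}$ and $J_N=0$. If $\bb\in J_l$ then $(\ba+\bb)_l=a_l+b_l$ and $(\ba\bb)_l=a_0^{p^l}b_l$.
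\end{enumerate}
Suppose that $R$ carries a nonnegative degree function that vanishes on $K$ and satisfies $\deg fg\le\deg f+\deg g$ and $\deg(f+g)\le\max(\deg f,\deg g)$. The \emph{size} of $\ba\in W(R)$ is $\max_l p^{-l}\deg a_l$. By (W1), size obeys the same two rules.

\paragraph{Jet functions.}
A \emph{jet function} on $Z$ is a polynomial over $K$ in the Witt components of the coordinates of a point of $Z(W(R))$. Its degree is computed with the weights $p^l$. By Hensel's lemma, such a point is the same thing as a point of $\bar Z(R)$ together with arbitrary components $(x_i)_l$, $l\ge1$. So the jet functions are the regular functions on the irreducible variety $\bar Z\times K^{d(N-1)}$.

Let $\bz$ be a $d$-tuple of Witt vectors whose components $\zeta_{il}$ are indeterminates of weight $w_ip^l$. For $z\in U$, the \emph{order} $v_z(G)$ of a jet function $G$ is the least weight of a monomial in the power series $G(\psi_z(\bz))$. Since $\psi_z$ is formally invertible over $\ZZ_p$, the $\zeta_{il}$ are formal coordinates at $z$. Hence $v_z(G)$ is finite if $G\ne0$.

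On a curve $\gamma\in\Gamma$, the jet functions form the ring $R_\gamma=K[\bar\gamma][a_1,\dots,a_{N-1}]$. We use two degree functions on it. Both give $a_l$ the degree $p^l$ for $l\ge1$. The coordinates $a_0,y,y'$ of $\bar\gamma$ have degree $1$ for $\deg$ and degree $0$ for $\deg_+$.

Let $\gamma(\ba)\in\gamma(W(R_\gamma))$ be the universal point. It has size $O(1)$, because it is obtained from $\ba$, $(y,0,\dots,0)$ and $(y',0,\dots,0)$ by $N$ Newton steps. A jet function $G$ on $Z$ has an expansion along $\gamma$,
\begin{equation}\label{eq:expand}
G(\psi_{\gamma(\ba)}(\bz))=\sum_\beta f_\beta\prod_{i,l}\zeta_{il}^{\beta_{il}},\qquad f_\beta\in R_\gamma .
\end{equation}
We write $w(\beta)$ for the weight of the monomial indexed by $\beta$.

\subsection{Proof of Theorem~\ref{thm:hor}}

The proof rests on two lemmas. The first supplies an auxiliary function. Its essential feature is that the bound on $\deg_+$ does not involve $\lambda_1$ or $\lambda_2$.

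\begin{lemma}\label{lem:aux}
Let $\lambda_1\ge\lambda_2\ge1$ be integers with $|U|<\lambda_1^{Q_A}\lambda_2^{Q-Q_A}$. Then there is a nonzero jet function $G$, with $v_z(G)\ge p^N$ for all $z\in U$, whose expansion along each $\gamma\in\Gamma$ satisfies
\[
\deg_+f_\beta=O(p^N+w(\beta)),\qquad \deg f_\beta=O(\lambda_\gamma p^N+w(\beta)).
\]
Here $\lambda_\gamma=\lambda_2$ if $\gamma$ lies in a fiber of $\varphi$, and $\lambda_\gamma=\lambda_1$ otherwise.
\end{lemma}

The second lemma bounds the number of zeros of a jet function on a curve.

\begin{lemma}\label{lem:zero}
For each $\varepsilon>0$ there is a constant $M_\varepsilon$ such that the following holds when $p\ge M_\varepsilon$. Let $\gamma(\alpha_1),\dots,\gamma(\alpha_t)$ be $\ZZ_p$-points of $\gamma$ whose coordinates $\alpha_i$ are distinct modulo $p$. For nonzero $f\in R_\gamma$, let $v_i(f)$ be the least weight of a monomial in $f(\gamma(\alpha_i+\bb))$, where $b_l$ has weight $p^l$. Then
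\[
\sum_{i=1}^tv_i(f)\le\varepsilon t\deg_+f+M_\varepsilon\deg f.
\]
\end{lemma}

We prove the lemmas in Sections~\ref{sec:aux} and~\ref{sec:zero}, and first deduce the theorem. Put $\varepsilon_0=(N+1)^{-d}$, $\lambda_1=\lfloor c_0r\rfloor$, $\lambda_2=\lfloor c_0k\rfloor$ and $k_0=1/c_0$, for a small constant $c_0>0$. Suppose, for a contradiction, that $|U|<\lambda_1^{Q_A}\lambda_2^{Q-Q_A}$. Take $G$ from Lemma~\ref{lem:aux} and put $\mu=\min_{z\in U}v_z(G)$. Then $p^N\le\mu<\infty$.

\paragraph{From points to curves.}
Let $\gamma\in\Gamma$ contain $t$ points of $U$, and let $z=\gamma(\alpha_i)$ be one of them. We have
\begin{equation}\label{eq:move}
G(\psi_{\gamma(\alpha_i+\bb)}(\bz))=G\bigl(\psi_z(\Theta(\kappa(\bb),\bz))\bigr).
\end{equation}
By Lemma~\ref{lem:nil} and (W1), the $l$th component of $\Theta_j(\kappa(\bb),\bz)$ has no terms of weight below $w_jp^l$. Its part of weight $w_jp^l$ is the $l$th component of $(\bb\xi*\bz)_j$, where $\xi=\gamma'(\alpha_i)$. So \eqref{eq:move} has no terms of total weight below $\mu$, which means that $v_i(f_\beta)\ge\mu-w(\beta)$.

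If $f_\beta\ne0$ and $w(\beta)\le\mu$, the two lemmas give
\[
t(\mu-w(\beta))\le c_1(\varepsilon t+M_\varepsilon\lambda_\gamma)\mu
\]
for a constant $c_1$. By (ii), $\lambda_\gamma\le c_0t$. Choose $\varepsilon$, and then $c_0$, so that $c_1(\varepsilon+M_\varepsilon c_0)\le\varepsilon_0$. We conclude that, along every curve of $\Gamma$,
\begin{equation}\label{eq:along}
f_\beta=0\quad\text{whenever}\quad w(\beta)<(1-\varepsilon_0)\mu .
\end{equation}

\paragraph{From curves back to a point.}
Choose $z\in U$ with $v_z(G)=\mu$, and let $G_0(\bz)\ne0$ be the part of weight $\mu$ of $G(\psi_z(\bz))$. For a curve of $\Gamma$ through $z$, the part of weight $\mu$ of \eqref{eq:move} is $G_0(\bb\xi*\bz)$. So \eqref{eq:along} shows that
\begin{equation}\label{eq:small}
\text{every monomial of $G_0(\bb\xi*\bz)$ has weight at most $\varepsilon_0\mu$ in $\bb$.}
\end{equation}
Take Witt vectors $\bb_1,\dots,\bb_d$ of indeterminates and consider
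\[
G_1=G_0(\bb_1\xi^1*\cdots*\bb_d\xi^d).
\]
This polynomial is homogeneous of weight $\mu$. It is also nonzero. Indeed, by Hensel's lemma, the image of \eqref{eq:word} on $W(K)^d$ contains every vector whose reduction lies in a certain dense subset of $K^d$.

Fix $j$, and write the argument of $G_0$ as $\bb_j\xi^j*\bm\eta$, where
\[
\bm\eta=(-\bb_j\xi^j)*\bb_1\xi^1*\cdots*\bb_d\xi^d .
\]
The coordinates of $\bm\eta$ are polynomials of degree at most $N$ in $\bb_1,\dots,\bb_d$. They do not depend on $\bb_j$ when $\bb_1=\dots=\bb_{j-1}=0$. Hence each of their monomials that involves $\bb_j$ also involves an earlier variable. By (W1), in every monomial of every Witt component of $\bm\eta$, the weight in $\bb_j$ is at most $N$ times the total weight in $\bb_1,\dots,\bb_{j-1}$.

Now take a monomial of $G_1$, with weight $\nu_j$ in $\bb_j$. Substituting $\bm\eta$ for $\bz$ in \eqref{eq:small} gives
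\[
\nu_j\le\varepsilon_0\mu+N(\nu_1+\dots+\nu_{j-1}),\qquad j=1,\dots,d.
\]
Therefore $\mu=\sum_j\nu_j<(N+1)^d\varepsilon_0\mu=\mu$. This contradiction proves Theorem~\ref{thm:hor}, given the two lemmas. \qed

\subsection{Proof of Lemma~\ref{lem:aux}}\label{sec:aux}

\paragraph{Invariant functions.}
Let $R$ be any $K$-algebra. Two points $z,z'\in Z(W(R))$ with the same reduction satisfy $z'=\psi_z(\zeta)$ for a unique $\zeta$ with entries in $J_1$. Since a product of $N$ elements of $J_1$ vanishes, $z'$ is a polynomial of degree $O(1)$ in $(z,\zeta)$, and $\zeta$ is such a polynomial in $(z,z')$. For the same reason, $z=\psi_{z'}(-\zeta)$.

For $l\ge1$, let $\Lambda_l$ be the additive group of those $\zeta$ with $\zeta_i\in J_{\min(w_i,l)}$ for all $i$. We claim that
\begin{equation}\label{eq:add}
\Theta(\zeta,\eta)\equiv\zeta+\eta\pmod{\Lambda_{l+1}}\qquad\text{for }\zeta,\eta\in\Lambda_l .
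\end{equation}
Each monomial of $\Theta_i-\zeta_i-\eta_i$ has at least two factors, and has weight at least $w_i$ by Lemma~\ref{lem:nil}. It lies in $J_{w_i}$ if all its factors have weight at most $l$, and in $J_{l+1}$ otherwise. This proves \eqref{eq:add}.

Write $z\sim_lz'$ if $z'\in\psi_z(\Lambda_l)$. By \eqref{eq:add}, this is an equivalence relation. Moreover, for $\zeta,\zeta'\in\Lambda_l$, we have $\psi_z(\zeta)\sim_{l+1}\psi_z(\zeta')$ if and only if $\zeta\equiv\zeta'\pmod{\Lambda_{l+1}}$.

We define a representative $\rho_l(z)$ of each $\sim_l$-class by induction. Let $\rho_1(z)$ be the point with the same reduction as $z$ whose components $(x_i)_j$, $j\ge1$, all vanish. Given $\rho_l$, write $z=\psi_{\rho_l(z)}(\zeta)$ with $\zeta\in\Lambda_l$, and put
\[
\Phi_{il}(z)=(\zeta_i)_l\qquad\text{for all $i$ with }w_i>l .
\]
These components describe the class of $\zeta$ modulo $\Lambda_{l+1}$. Let $\zeta^*$ be obtained from $\zeta$ by setting all other components to zero, and put $\rho_{l+1}(z)=\psi_{\rho_l(z)}(\zeta^*)$. Finally, put $\Phi_{i0}=(x_i)_0$.

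We have defined $d-\rk H^l$ functions at each \emph{level} $l=0,\dots,N-1$, all constant on $\sim_N$-classes. The construction uses $O(1)$ ring operations and deletions of components, so $\Phi_{il}$ is a jet function of degree $O(p^l)$. If $l\ge1$ and the entries of $\eta$ lie in $J_l$, then \eqref{eq:add} gives
\begin{equation}\label{eq:linear}
\Phi_{il}(\psi_z(\eta))=\Phi_{il}(z)+(\eta_i)_l ,
\end{equation}
and the functions of lower level do not change. The same construction on $A$ gives functions $\Phi^A_{il}$.

\paragraph{The choice of $G$.}
We use three types of functions of level $l$:
\[
\text{type 1: }\ \Phi^A_{il}\circ\varphi,\qquad\text{type 2: }\ \Phi_{il},\qquad\text{type 3: }\ (x_i)_l .
\]
For $l\ge1$, each of them obeys a rule like \eqref{eq:linear}, by (W2). The increment is a linear form in $(\eta_1)_l,\dots,(\eta_d)_l$ whose coefficients are regular functions of $\bar z$. At the reduction of a fixed point of $U$, the forms of any one type are independent; for type~1 this holds because $\varphi$ is a submersion. There are at most $d-\rk H^l$ functions of type~1, since $d\varphi$ maps $TZ/H^l$ onto $TA/H_A^l$.

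We can therefore select $d$ functions of level $l$ with independent forms, as follows. Take all those of type~1, add functions of type~2 until there are $d-\rk H^l$, and complete with functions of type~3. At level $0$ do the same, with differentials in place of the linear forms. In total we select $Q_A$ functions of type~1 and $Q-Q_A$ of type~2.

The $dN$ selected functions are algebraically independent. Indeed, those of level $0$ map $\bar Z$ dominantly to $K^d$, and over a generic point of $\bar Z$ the others can be given arbitrary values, one level after another.

Consider the monomials in the selected functions in which a function of level $l$ has exponent less than $\lambda_1p^{N-l}$, $\lambda_2p^{N-l}$ or $p^{N-l}$, according as its type is 1, 2 or 3. Their number is $\lambda_1^{Q_A}\lambda_2^{Q-Q_A}\Pi$, where $\Pi=\prod_lp^{d(N-l)}$.

In a monomial of weight below $p^N$, the exponent of $\zeta_{il}$ is less than $p^{N-l}$. So the condition $v_z(G)\ge p^N$ amounts to at most $\Pi$ linear equations. Since $|U|<\lambda_1^{Q_A}\lambda_2^{Q-Q_A}$, some nonzero combination $G$ of our monomials satisfies this condition at all points of $U$.

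\paragraph{Degrees along a curve.}
Fix $\gamma\in\Gamma$ and a large constant $c_2$. For a series $f$ with coefficients $f_\beta\in R_\gamma$, as in \eqref{eq:expand}, put
\[
\|f\|=\sup_\beta\max\{0,\ \deg f_\beta-c_2w(\beta)\}.
\]
Define $\|f\|_+\le\|f\|$ in the same way from $\deg_+$. Both obey the rules for a degree function.

Call a Witt vector \emph{tame} if it has the form $\sum_\alpha\mathbf c_\alpha\bz^\alpha$, where $\mathbf c_\alpha\in W(R_\gamma)$ has size $O(1+|\alpha|)$. A polynomial of degree $O(1)$ in $O(1)$ tame vectors is tame. For $\alpha\ne0$, the $l$th component of $\mathbf c_\alpha\bz^\alpha$ has coefficients of degree $O(|\alpha|p^l)$ and monomials of weight at least $|\alpha|p^l$. For large $c_2$, this term has size $0$ with respect to $\|\cdot\|$. Hence, for both $\|\cdot\|$ and $\|\cdot\|_+$, the size of a tame vector is at most that of its constant term.

By \eqref{eq:psi}, the coordinates of $z=\psi_{\gamma(\ba)}(\bz)$ are tame. Let $\Phi$ be a selected function of level $l$. We have three estimates.
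\begin{enumerate}
\item[(a)] We always have $\|\Phi(z)\|=O(p^l)$, because $z$ has size $O(1)$.

\item[(b)] If $\Phi$ has type 1 and $\gamma$ lies in a fiber, then $\|\Phi(z)\|=0$. Indeed, $\varphi(z)$ is tame and its constant term is a point of $A(W(K))$, so it has size $0$.

\item[(c)] If $\Phi$ has type 1 or 2, then $\|\Phi(z)\|_+=0$. For type 2, let $z_0=\gamma((a_0,0,\dots,0))$, whose components lie in $K[\bar\gamma]$. Since $\ba-(a_0,0,\dots,0)\in J_1$, Lemma~\ref{lem:nil}(b) gives $\gamma(\ba)=\psi_{z_0}(\kappa)$ with $\kappa\in\Lambda_N$, and $\kappa$ has size $O(1)$. The point $z'=\psi_z(-\kappa)$ is tame with constant term $z_0$, so it has size $0$ for $\|\cdot\|_+$. As $z'\sim_Nz$, we have $\Phi(z)=\Phi(z')$, and the claim follows. For type 1, apply the same argument in $A$ to the horizontal curve $\varphi\circ\gamma$ and the tame point $\varphi(z)$.
\end{enumerate}
Together with the bounds on the exponents in $G$, these estimates give $\|G(z)\|=O(\lambda_\gamma p^N)$ and $\|G(z)\|_+=O(p^N)$. This proves the lemma. \qed

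\subsection{Proof of Lemma~\ref{lem:zero}}\label{sec:zero}

\paragraph{Reduction to a line.}
Let $g$ and $h$ be the polynomials of the chart $\gamma$. Multiply $f$ by $\bar h^{\deg f}$ to eliminate $y'$, and take the resultant with $\bar g$ with respect to $y$. Since $\bar g$ is irreducible and monic in $y$, we obtain a nonzero polynomial in $a_0,\dots,a_{N-1}$. Its two degrees are $O(\deg f)$ and $O(\deg_+f)$. It is a multiple of $f$ in $R_\gamma$, so its orders $v_i$ are at least those of $f$. After adjusting $\varepsilon$, it suffices to treat $f\in K[a_0,\dots,a_s]$, for $s\le N-1$.

We use induction on $s$. For $s=0$ we count roots with multiplicity. Let $s\ge1$. The quantities $v_i$, $\deg$ and $\deg_+$ are additive on products, so we may assume that $f$ is irreducible. By induction we may also assume that the highest exponent $e$ of $a_s$ in $f$ is positive. Then
\begin{equation}\label{eq:e}
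p^s\le ep^s\le\deg_+f .
\end{equation}

\paragraph{A second polynomial.}
Define $\nabla_jf=\partial_{b_j}f(\ba+\bb)|_{\bb=0}$. This derivation commutes with Witt translations. By (W1),
\[
\nabla_j=\partial_j+\sum_{l>j}c_{jl}(a_0,\dots,a_{l-1})\,\partial_l ,
\]
where $\partial_l=\partial/\partial a_l$ and $c_{jl}$ is homogeneous of weight $p^l-p^j$.

Adding a vector whose only nonzero component is $b_{s-1}$ produces, in position $s$, the carry $\bigl(a_{s-1}^p+b_{s-1}^p-(a_{s-1}+b_{s-1})^p\bigr)/p$. Hence $\nabla_{s-1}=\partial_{s-1}-a_{s-1}^{p-1}\partial_s$. The $p$th power of this operator is a derivation that kills $a_0,\dots,a_{s-1}$ and sends $a_s$ to $-(p-1)!=1$. That is,
\[
\nabla_{s-1}^{\,p}=\partial_s .
\]
If $\nabla_jf=0$ for all $j<s$, it follows that all partial derivatives of $f$ vanish. Then $f$ is a $p$th power, which contradicts its irreducibility.

So $f'=\nabla_jf\ne0$ for some $j<s$. We have $\deg f'<\deg f$, so $f$ and $f'$ are coprime. Also $\deg_+f'\le\deg_+f$, and the exponents of $a_s$ in $f'$ are at most $e$. By translation invariance, both $v_i(f)$ and $v_i(f')$ are at least
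\[
u_i=v_i(f)-p^{s-1}.
\]

\paragraph{Elimination.}
Let $\Delta\in K[a_0,\dots,a_{s-1}]$ be the $2e\times2e$ Sylvester determinant of $f$ and $f'$, both regarded as polynomials of degree $e$ in $a_s$. It is nonzero, and
\[
\deg\Delta\le2e\deg f,\qquad\deg_+\Delta\le2e\deg_+f .
\]
The substitution $\ba=\alpha_i+\bb$ replaces $a_s$ by $b_s$ plus a polynomial in $b_0,\dots,b_{s-1}$. Resultants are invariant under translation, so $\Delta(\alpha_i+\bb)$ is the Sylvester determinant of $f(\alpha_i+\bb)$ and $f'(\alpha_i+\bb)$ with respect to $b_s$.

Each row of this matrix lists the coefficients of a polynomial of order at least $u_i$. So the entries in the column of $b_s^j$ have order at least $\max(0,u_i-jp^s)$. Fix $0<\theta<1$. The columns with $0\le j\le\theta e$, of which there are at least $\theta e$, give $v_i(\Delta)\ge\theta e(u_i-\theta ep^s)$. For $p\ge1/\theta$, this and \eqref{eq:e} yield
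\[
v_i(f)\le2\theta\deg_+f+\frac{v_i(\Delta)}{\theta e}.
\]
Sum over $i$, and apply the induction hypothesis to $\Delta$ with $\theta^2$ in place of $\varepsilon$. If $M'$ is the corresponding constant, we get
\[
\sum_iv_i(f)\le4\theta t\deg_+f+\frac{2M'}{\theta}\deg f .
\]
Taking $\theta\le\varepsilon/4$ completes the proof of the lemma, and with it that of Theorem~\ref{thm:hor}. \qed

\section{Unit circles in space}\label{sec:unit}

\subsection{Proof of Theorem~\ref{thm:two}(a)}

Invert about the origin and rescale. The anchored circles become lines tangent to the unit sphere. Write each line as $\{u+sv\}$, with $(u,v)$ an orthonormal pair. We discard the at most $2n$ incidences that occur at the origin or have $s=0$.

Let $A_2\cong SO_3(\CC)$ be the variety of complex orthonormal pairs, and put $Z=A_2\times\{s\ne0\}$. Let $\varphi_1=u+sv\in\CC^3$ and $\varphi_2=(u,v)$. Let $R_1,R_2,R_3$ be the vector fields on $A_2$ that rotate the pair about $u$, $v$ and $u\times v$, respectively. They satisfy $[R_1,R_2]=\pm R_3$.

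The map $d\varphi_1$ sends $\partial_s$, $R_3$ and $R_2$ to $v$, $v-su$ and $v\times u$. So $\varphi_1$ is a submersion, and its fibers are tangent to $R_1+sR_2$. Hence
\[
H=\langle\partial_s,\,R_1+sR_2\rangle,\qquad H^2=\langle\partial_s,R_1,R_2\rangle,\qquad H^3=TZ,
\]
and $Q=7$. Take $H_1=T\CC^3$ and $H_2=\langle R_1,R_2\rangle$, so that $Q_1=3$ and $Q_2=4$. Let $U$ be the set of remaining incidences. Both cases of Corollary~\ref{cor:count} give $|U|^6=O(m^4n^3)$, unless $|U|=O(m+n)$. \qed

\subsection{Proof of Theorem~\ref{thm:unit}}

\paragraph{A bootstrapping bound.}
We use anchoring, as suggested in~\cite{SSZl}. Let $c\ge1$ be the constant in Theorem~\ref{thm:two}(a), and call a circle rich if it contains at least $2c$ points of $P$. If $n_o$ rich circles pass through $o\in P$, then $2cn_o\le c(m^{2/3}n_o^{1/2}+m+n_o)$, so $n_o=O(m^{4/3})$. Summing over $o$ gives
\begin{equation}\label{eq:boot}
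I(P,C)=O(m^{7/3}+n).
\end{equation}

\paragraph{Partitioning.}
We insert \eqref{eq:boot} into the inductive scheme of~\cite{SS,SSZl}, using three known facts.
\begin{enumerate}
\item[(F1)] For $D\ge1$ there is a nonzero polynomial $f$ of degree at most $D$ whose zero set $Z(f)$ divides $\RR^3$ into $O(D^3)$ cells. Each cell contains $O(m/D^3)$ points of $P$ and meets $O(n/D^2)$ circles of $C$~\cite{Guth,GK}.
\item[(F2)] On an irreducible surface of constant degree that is not a plane or a sphere, $m$ points and $n$ circles have $O(m+n)$ incidences~\cite[Lemma 3.2]{SSZ}.
\item[(F3)] Given a finite set of circles on an irreducible surface of degree $D>400$, all but $O(D^2)$ of them contain only $O(D)$ points that lie on a second circle of the set (\cite{GZ}; see~\cite[Section 2.5]{Zahl}).
\end{enumerate}

Put $T=m^{7/15}n^{4/5}+m^{2/3}n^{1/3}q^{1/3}+n$. We prove $I(P,C)\le M(T+m)$ by induction on $n$, for a large constant $M$. This is clear for bounded $n$, and it follows from \eqref{eq:boot} if $m^{7/15}n^{-1/5}\le2$. Otherwise, apply (F1) with
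\[
D=\min\{m^{7/15}n^{-1/5},\ c'n^{1/2}\},
\]
where $c'>0$ is a small constant. If the minimum is the first value, then by \eqref{eq:boot} the cells contribute $O(m^{7/3}/D^4+nD)=O(T)$ incidences. If it is the second, each point in a cell has $O(1)$ incidences.

Order the irreducible components of $Z(f)$, and assign each point and each circle contained in $Z(f)$ to the first component that contains it. Consider an incidence on $Z(f)$ whose circle is not assigned to the component of its point. The circle is then not contained in that component. So B\'ezout's theorem bounds the number of such incidences by $O(nD)=O(T)$.

Suppose that $m_i$ points and $n_i$ circles are assigned to the $i$th component. On a plane or a sphere, two points lie on at most two unit circles. The only exception is a pair of antipodal points on a unit sphere, and we avoid it by splitting the points into two sets. Theorem~\ref{thm:PS} then gives $O(m_i^{2/3}n_i^{1/3}q^{1/3}+m_i+n_i)$ incidences, and the first terms sum to $O(T)$ by H\"older's inequality. On the other components of degree at most $400$ we use (F2).

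On the remaining components we use (F3). It leaves only the incidences between the exceptional circles and the $m'$ points that lie on two circles assigned to their component. For small $c'$ there are at most $n/2$ exceptional circles in all, so the induction hypothesis applies to them. Altogether,
\[
I(P,C)\le O(T+m-m')+M(2^{-1/3}T+m').
\]
This is at most $M(T+m)$ when $M$ is large. \qed

\section{Point-circle tangencies in the plane}\label{sec:tan}

\paragraph{The setup.}
After a rotation, no given direction is vertical. A directed point is then a triple $(x,y,z)$, where $z$ is the slope. A circle tangent to it has center $(x+sz,\,y-s)$ for some $s\ne0$. Accordingly, put $Z=\{(x,y,z,s)\in\CC^4\mid s(1+z^2)\ne0\}$ and
\[
\varphi_1=(x,y,z),\qquad\varphi_2=\bigl(x+sz,\ y-s,\ s^2(1+z^2)\bigr).
\]
The map $\varphi_2$ records the center and the squared radius of the circle.

\paragraph{Proof of Theorem~\ref{thm:two}(b).}
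Both maps are submersions to $\CC^3$. Their fibers are tangent, respectively, to $\partial_s$ and to
\[
X=\partial_x+z\,\partial_y-\frac{1+z^2}{s}\,\partial_z+z\,\partial_s .
\]
The bracket $[\partial_s,X]$ is a nowhere vanishing multiple of $\partial_z$, and $[\partial_z,X]\equiv\partial_y$ modulo $\partial_z$ and $\partial_s$. So the ranks are $(2,3,4)$, and $Q=7$.

The image $d\varphi_1(H)$ lies in $H_1=\langle\partial_x+z\partial_y,\ \partial_z\rangle$, for which $Q_1=4$. Take $H_2=T\CC^3$, so that $Q_2=3$. Let $U$ be the set of tangencies. Both cases of Corollary~\ref{cor:count} give $|U|^6=O(m^3n^4)$, unless $|U|=O(m+n)$. \qed

\section{Generalizations}\label{sec:gen}

We now turn to general families. We first treat those with three parameters, then remove the assumption on parameters, and finally show that the bounds are attained.

\subsection{Proof of Theorem~\ref{thm:three}}

The set $\{(x,\gamma)\in\CC^3\times\cC\mid x\in\gamma\}$ is a finite union of irreducible locally closed sets. For every irreducible locally closed subset $Z$ of it, we show that the set $U=Z\cap(P\times C)$ satisfies the asserted bound, with a constant that depends on $Z$. By induction on $\dim Z$, we may replace $Z$ by any fixed dense open subset.

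Let $\varphi_1$ and $\varphi_2$ be the two projections, and let $A_1$ and $A_2$ be the closures of their images. If one of the projections is generically finite, then after shrinking $Z$ we have $|U|=O(m+n)$.

Otherwise $\dim A_1\le\dim A_2=\dim Z-1$, and $A_1$ contains the generic curve of $A_2$. It follows that $\dim A_2\ge1$, so $A_1$ contains infinitely many curves, and $\dim A_1\ge2$. The case $\dim A_1=2$, $\dim A_2=3$ is excluded by hypothesis. Hence
\[
\dim A_1=\dim A_2=\dim Z-1\in\{2,3\}.
\]
Shrink $Z$, $A_1$ and $A_2$ so that they are smooth and affine, both projections are submersions, and all the $H^l$ have constant rank, where $H=\ker d\varphi_1\oplus\ker d\varphi_2$.

If $H^2=H$, then by the Frobenius theorem $H$ has an integral surface. Locally this surface is the product of an arc in $\CC^3$ and an arc in $\cC$. Distinct irreducible curves cannot share an arc, so this is impossible. Therefore $\rk H^2=3$, and two cases remain.

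\paragraph{The case $H^3\ne H^2$.}
The ranks are $(2,3,4)$, so $Q=7$. Corollary~\ref{cor:count}, with $H_j=TA_j$ and $Q_1=Q_2=3$, gives
\[
|U|=O(m^{2/3}n^{1/2}+m^{1/2}n^{2/3}+m+n).
\]

\paragraph{The case $H^3=H^2$.}
Now $H^2$ is tangent to a foliation with three-dimensional leaves, and each component of a fiber lies in a single leaf.

We claim that every leaf $L$ is a variety of constant complexity. Fix $z\in L$, and consider the points reached from $z$ by moving along components of fibers of $\varphi_1$, $\varphi_2$ and $\varphi_1$, in this order. They form a constructible subset of $L$ of constant complexity. It has dimension three, because $H^2\ne H$. A three-dimensional component of its Zariski closure in $Z$ is generically tangent to $H^2$. It is therefore invariant under the vector fields of $H^2$, and so it is a union of leaves. Such a three-dimensional variety is smooth, and being irreducible it is a single leaf. Thus it equals $L$, as claimed.

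Let $m_L=|\varphi_1(U\cap L)|$ and $n_L=|\varphi_2(U\cap L)|$. Fibers have $O(1)$ components, so $\sum_Lm_L=O(m)$ and $\sum_Ln_L=O(n)$. The closure of $\varphi_1(L)$ is an irreducible surface that contains all curves of $\varphi_2(L)$, and each point of $\varphi_1(L)$ lies on infinitely many of them. This surface is infinitely ruled, so $n_L\le\pi$.

Both projections have rank two on $L$. After composition with generic linear maps to $\CC^2$, they are submersions on a Zariski neighborhood of $U\cap L$ in $L$ that has constant complexity. Apply Corollary~\ref{cor:count} there, with $Q=4$ and $Q_1=Q_2=2$. Its constants are uniform in $L$. By H\"older's inequality,
\[
|U|=O\Bigl(\sum_L\bigl(m_L^{2/3}n_L^{2/3}+m_L+n_L\bigr)\Bigr)=O(m^{2/3}n^{1/3}\pi^{1/3}+m+n).
\]
This completes the proof. \qed

\subsection{Proof of Theorem~\ref{thm:main}}

Complexify the curves, and let $E$ bound their degrees. The polynomial $F$ vanishes on $\gamma\times\gamma$ for every $\gamma\in\cC$. For $x\in\CC^3$, put $S_x=\{y\mid F(x,y)=0\}$, and let $\Sigma=\{x\mid S_x=\CC^3\}$. Then $\Sigma$ is a proper subvariety, and its two-dimensional components are null. A null surface through a point $x\notin\Sigma$ is a component of $S_x$. In particular, null surfaces have constant degree, and only $O(1)$ of them pass through such a point.

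\paragraph{Curves on no null surface.}
Let $\mathcal N$ be the constructible family of all curves $\gamma\subset\CC^3$ of degree at most $E$ such that $F$ vanishes on $\gamma\times\gamma$ and $\gamma$ lies on no null surface. We claim that $\dim\mathcal N\le3$.

Only finitely many curves of $\mathcal N$ lie in $\Sigma$. For any other $\gamma\in\mathcal N$, take $x\in\gamma\setminus\Sigma$ and a component $V$ of $S_x$ that contains $\gamma$. Since $V$ is not null, $V'=\{y\in V\mid V\subset S_y\}$ is a proper subvariety of $V$. If $\gamma\subset V'$, then $\gamma$ is a component of $V'$. Otherwise $\gamma$ is a component of $V\cap S_y$ for all but finitely many $y\in\gamma$.

So there is a two-dimensional set of pairs $(x,y)\in\gamma\times\gamma$, each of which determines $\gamma$ in this way up to finitely many choices. All such pairs lie in the five-dimensional zero set of $F$. Hence $\dim\mathcal N+2\le5$, as claimed.

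Next, no surface $V$ is infinitely ruled by $\mathcal N$. Otherwise, for generic $x\in V$, the set $S_x$ would contain infinitely many curves on $V$, and $V$ would be null. In particular, no surface contains a three-dimensional subfamily of $\mathcal N$. Theorem~\ref{thm:three}, with $\pi=0$, now bounds the incidences with the curves of $C\cap\mathcal N$.

\paragraph{Curves on null surfaces.}
At most $O(q)$ curves of $C$ lie in $\Sigma$. By Theorem~\ref{thm:PS}, they have $O(m^{2/3}n^{1/3}q^{1/3}+m+n)$ incidences. The other curves have $O(n)$ incidences with points of $\Sigma$.

Assign each remaining curve of $C\setminus\mathcal N$ to one null surface $V$ that contains it. Let $n_V\le q$ be the number of curves assigned to $V$, and let $m_V=|P\cap V\setminus\Sigma|$. Then $\sum_V m_V=O(m)$ and $\sum_V n_V\le n$. Theorem~\ref{thm:PS} on each surface, followed by H\"older's inequality, again gives $O(m^{2/3}n^{1/3}q^{1/3}+m+n)$ incidences. \qed

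\subsection{Lines in three dimensions: Proof of Theorem~\ref{thm:tight}}

For points $(x,y,z)$ and $(x',y',z')$, put
\[
F_1=z'-z+xy'-x'y,\qquad F_2=(x'-x)(z'-z)-(y'-y)^2,\qquad F_3=z'-z .
\]
If some $F_i$ vanishes on one pair of distinct points of a line, it vanishes on all pairs. Let $\mathcal L$ be the three-dimensional family of lines for which this happens. It has almost two degrees of freedom, with $F=F_1F_2F_3$.

The polynomial $F_1$ is a nondegenerate alternating form in homogeneous coordinates, and $F_2$ is a nondegenerate quadratic form in the difference of the points. So neither vanishes on $V\times V$ for a surface $V$. The null surfaces, and also the infinitely ruled ones, are therefore the horizontal planes. The terms $m$ and $n$ are trivially attained. For the other terms we use integer grids, modeled on the usual planar ones.

\paragraph{The term $m^{1/2}n^{2/3}$.}
For positive integers $k$ and $r$, take the lines
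\[
y=ax+b,\quad z=bx+c,\qquad 1\le a\le k,\quad1\le b\le kr,\quad1\le c\le kr^2,
\]
with integer coefficients, and the integer points of $[1,r]\times[1,2kr]\times[1,2kr^2]$. The lines satisfy $F_1=0$, and none lies in a horizontal plane. There are $4k^2r^4$ points, $k^3r^3$ lines and $k^3r^4$ incidences. Choosing $k=\Theta(n^{2/3}m^{-1/2})$ and $r=\Theta(m^{1/2}n^{-1/3})$ gives $\Omega(m^{1/2}n^{2/3})$ incidences. If one of these values is below $1$, the term is $O(m+n)$.

\paragraph{The term $m^{2/3}n^{1/2}$.}
Take instead the lines
\begin{equation}\label{eq:grid}
y=ax+b,\quad z=a^2x+c,\qquad1\le a\le k,\quad1\le b\le kr,\quad1\le c\le k^2r,
\end{equation}
and the integer points of $[1,r]\times[1,2kr]\times[1,2k^2r]$. These lines satisfy $F_2=0$, and again none lies in a horizontal plane. There are $4k^3r^3$ points, $k^4r^2$ lines and $k^4r^3$ incidences. Choose $k=\Theta(n^{1/2}m^{-1/3})$ and $r=\Theta(m^{2/3}n^{-1/2})$, with the same proviso.

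\paragraph{The term $m^{2/3}n^{1/3}q^{1/3}$.}
Put $j=\lfloor n/q\rfloor$. If $m<j$, the term is $O(n)$. Otherwise, place an extremal Szemer\'edi--Trotter configuration of $\lfloor m/j\rfloor$ points and $q$ lines in each of $j$ horizontal planes.

\paragraph{Circles.}
In suitable linear coordinates $(\xi,\eta,\rho)$, the directions of the lines \eqref{eq:grid} are zeros of the form $\sigma=\xi^2+\eta^2-\rho^2$. Translate the configuration so that $\rho>0$ and $\sigma\ne-1$ at all its points.

Regard a point as the circle with center $(\xi,\eta)$ and radius $\rho$. The circles on one of our lines are all tangent to one directed point, located where the line meets $\rho=0$. Each directed point arises from at most two lines. Since the roles of points and curves are exchanged, Theorem~\ref{thm:two}(b) is tight.

Finally, consider the map $\Psi=(2\xi,\,2\eta,\,1-\sigma)/(1+\sigma)$. It is injective for $\rho>0$ and satisfies $|\Psi|^2=1+4\rho^2/(1+\sigma)^2$. The function $\sigma$ is affine along each of our lines, so $\Psi$ maps it into a line. This line is tangent to the unit sphere at the image of the point with $\rho=0$. An inversion turns these tangent lines into anchored unit circles, so Theorem~\ref{thm:two}(a) is tight as well. \qed

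\section{Conclusion}

Theorems~\ref{thm:main}--\ref{thm:tight} settle the worst-case incidence problem for curves with almost two degrees of freedom in three dimensions. In particular, in the absence of degenerate surfaces, the bound $O(m^{3/5}n^{3/5}+m+n)$ is attained only where it is linear.

Several questions remain open. Our lower bounds use highly symmetric families, and we do not determine the order of magnitude for each individual family. For almost $s\ge3$ degrees of freedom, the curves through a point form a family of dimension greater than one, so Corollary~\ref{cor:count} does not apply directly; an extension to such fibers might improve Theorem~\ref{thm:unit}. Finally, the proof uses the configuration modulo a power of $p$, and it gives no bound for arbitrary configurations over finite fields.

\end{document}
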